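\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fz}{\mathfrak Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\sG}{\mathsf G}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
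\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title[Gamma factors and mirror symmetry]{Gamma Factors and Mirror Symmetry for Calabi--Yau Hypersurfaces in Quiver Flag Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J33; Secondary 14M15, 16G20, 22E50.}

\begin{document}

\begin{abstract}
A mirror construction should exchange Hodge numbers. We give one that does so for the anticanonical hypersurface in every Fano quiver flag variety, and more generally in Fano moduli spaces of framed quiver representations. The mirror is an explicit Calabi--Yau hypersurface of degree $(2,\dots,2)$ in a product of projective lines. For the Grassmannian it compactifies a fibre of the Eguchi--Hori--Xiong superpotential. We compute its stringy Hodge numbers by expressing a $p$-adic oscillatory integral in terms of Rankin--Selberg gamma factors. This also gives an Abelian/non-Abelian correspondence on the mirror side.
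\end{abstract}

\maketitle

\section*{Introduction}
The Greene--Plesser mirror \cite{GP} of a smooth hypersurface $Z$ of degree $n$ in $\PP^{n-1}$ is a Calabi--Yau compactification $Y$ of
\[\{x_1+\dots+x_n=c,\ x_1\cdots x_n=t\},\]
and the Hodge diamond of $Y$ is a reflection of that of $Z$. Batyrev--Borisov \cite{BB} proved the same for Calabi--Yau complete intersections in Gorenstein toric Fano varieties. Mirrors are usually singular, so the precise statement uses the stringy $E$-function \cite{Bat}:
\begin{equation}\label{eq:mirror}
E_{\st}(Y;u,v)=(-u)^{\dim Z}E(Z;u^{-1},v).
\end{equation}

In this paper we prove \eqref{eq:mirror} for hypersurfaces in a large class of non-Abelian GIT quotients $X=V/\!/G$. It contains all Fano \emph{quiver flag varieties} \cite{Craw,Kal1}. These are the towers of Grassmann bundles in which each stage parametrises quotients of a direct sum of trivial bundles and earlier tautological bundles. Grassmannians and type $A$ flag varieties are examples, but in general $X$ is neither homogeneous nor toric. To each such $X$ we attach an explicit Laurent polynomial $W_t$ in $N=\dim X$ variables (Definition \ref{def:W}).

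\begin{thm}[Theorem \ref{thm:main}]\label{thm:i1}
Let $X$ be a Fano quiver flag variety, or more generally a Fano framed quiver moduli space in the sense of Definition \ref{def:X}, of dimension $N\ge2$. Let $Z\subset X$ be a smooth anticanonical hypersurface. For general $(t,c)$, the closure $Y$ of $\{W_t=c\}$ in $(\PP^1)^N$ is a Calabi--Yau variety with Gorenstein canonical singularities, and \eqref{eq:mirror} holds. That is,
\[h^{p,q}_{\st}(Y)=h^{N-1-p,q}(Z)\qquad\text{for all }p,q.\]
\end{thm}

Hori--Vafa \cite{HV} approach non-Abelian quotients through the toric variety $X^{\ab}=V/\!/T$, where $T$ is a maximal torus; see also \cite{CKS}. The mirror of its anticanonical hypersurface is a hypersurface $A$ in a torus $H$. It carries an action of the Weyl group, and its dimension is too large by $2\ell$, the number of roots of $G$. The next theorem says that $Y$ realises one isotypic part of $A$. Write $\#^{\varepsilon}$ for the part of the point count on which the Weyl group acts as it does on $\det V$, and set
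\begin{equation}\label{eq:chi}
\chi_m(q)=\sum_p(-q)^p\chi(X,\Omega_X^p\otimes K_X^{-m}),\qquad
\Xi(q)=(q-1)\sum_{m\ge1}q^{-m-1}\chi_m(q).
\end{equation}
The series $\Xi$ is a rational function of $q$.

\begin{thm}[Theorem \ref{thm:count}]
Over a finite field $\FF_q$ of large characteristic, and for general $(t,c)$, the stringy point count of $Y$ is
\[\#_{\st}Y=q^{-\ell}\bigl(\#^\varepsilon A-q^{-1}\#^\varepsilon H\bigr)+(-1)^N\Xi(q).\]
\end{thm}

For the Grassmannian $\Gr(n,r)$ of $r$-dimensional quotients, $W_t$ is the superpotential of Eguchi--Hori--Xiong \cite{EHX}. Batyrev--Ciocan-Fontanine--Kim--van Straten \cite{BCKS1,BCKS2} derived it from a toric degeneration and used it to propose mirror Calabi--Yau varieties. Its fibres are in general degenerate with respect to their Newton polytope, so \cite{BB} does not apply to them. Marsh--Rietsch \cite{MR} proved the mirror theorem for the quantum connection of the Grassmannian. Coates--Doran--Kalashnikov \cite{CDK} proposed a mirror of Greene--Plesser type for its anticanonical hypersurface, and left the comparison of Hodge numbers open. They also asked how the reduction to toric geometry can be reversed on the mirror side. Salerno--Whitcher--Yu \cite{SWY} showed that their candidate fails for $\Gr(4,2)$ and $\Gr(5,2)$. Beyond flag varieties, Kalashnikov \cite{Kal2} constructed toric degenerations and candidate Laurent polynomial mirrors for $Y$-shaped quivers.

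We treat hypersurfaces only, and the framing is essential to our argument. We make no claims about Gromov--Witten invariants, or about the existence of a crepant resolution of $Y$.

\section*{Overview of results}
\subsection*{From Hodge numbers to oscillatory integrals}
Stringy $E$-functions are determined by $p$-adic volumes. This method goes back to Batyrev and Ito \cite{Ito}, and Groechenig--Wyss--Ziegler \cite{GWZ} used it to prove mirror symmetry for Higgs bundles. The volume of $\{W_t=c\}$ over a $p$-adic field is the Fourier transform of the integral of $\psi(-sW_t)$ over the torus, where $\psi$ is an additive character. We compute this integral in Theorem \ref{thm:osc}. When $s$ has valuation $m>0$ it is, suitably normalised, $(-1)^N\chi_m(q)$. This is a $p$-adic counterpart of the mirror-symmetric Gamma conjecture \cite{GI}, with the Hirzebruch class in place of the Gamma class.

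\subsection*{From oscillatory integrals to gamma factors}
For projective space, Tate's thesis expresses the integral through a product of $n$ gamma factors. In general we obtain an integral over representations of a $p$-adic general linear group at each vertex of the quiver, with a Rankin--Selberg gamma factor for each arrow. The Fano condition eliminates the wildly ramified representations. The unramified ones give $\chi_m(q)$, and the tamely ramified ones give the Hori--Vafa mirror.

The idea of representing gamma factors by varieties with a potential is due to Braverman--Kazhdan \cite{BrK}, and our matrix operations are modelled on the unipotent crystals of Berenstein--Kazhdan \cite{BeK}. Mirror integrals are related to real Whittaker functions in \cite{GKLO}. Over finite fields, Bessel functions are related to Kloosterman sheaves in \cite{Zel,CGZ}.

\section*{Plan of the paper}
In \S\ref{sec:mirror} we define $W_t$ and show that $Y$ is Calabi--Yau. In \S\ref{sec:whittaker} we match the steps in this definition with operations on the Bernstein centre. We compute the oscillatory integral in \S\ref{sec:osc}, and the Hodge numbers in \S\ref{sec:hodge}.

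\section{Framed quiver moduli and their mirrors}\label{sec:mirror}
\subsection{Background on quiver moduli}\label{sec:quiver}
Let $Q$ be a quiver with vertices $0,\dots,\rho$, in which each arrow $a$ goes from a vertex $a^-$ to a vertex $a^+>a^-$. Fix positive integers $r_i$ with $r_0=1$. For $i\ge1$ set
\[n_i=\sum_{a^+=i}r_{a^-},\qquad k_i=n_i-r_i,\qquad\theta_i=n_i-\sum_{a^-=i}r_{a^+}.\]
We assume throughout that $k_i>0$. The group $G=\prod_{i\ge1}\GL(r_i)$ acts on $V=\bigoplus_a\Hom(\CC^{r_{a^-}},\CC^{r_{a^+}})$, with determinant $\theta=(\theta_i)$. Let $T$ be the diagonal torus, $\fS$ the group of permutation matrices in $G$, and $\ell=\sum_{i}\binom{r_i}2$.

The weights of $T$ on $V$ are indexed by the arrows of a quiver $Q^{\ab}$, which has $r_i$ vertices over $i$ and $r_{a^-}r_{a^+}$ arrows over $a$. A \emph{flow} assigns a non-negative real number to each arrow of $Q^{\ab}$. Its net inflow at the vertices other than $0$ is the corresponding linear combination of weights. A \emph{wall} is a cone generated by a set of weights that does not span the character space of $T$.

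\begin{mydef}\label{def:X}
The quotient $X=V/\!/_\theta G$ is a \emph{Fano framed quiver moduli space} if it is non-empty and $\theta$ lies on no wall.
\end{mydef}

In this case semistability and stability agree for $T$, and hence for $G$. Thus $X$ and $X^{\ab}=V/\!/_\theta T$ are smooth Fano varieties, of dimensions $N=\sum r_ik_i$ and $N+2\ell$.

\begin{eg}
The quiver flag variety of $Q$ is the quotient for the character $(1,\dots,1)$. Every quiver flag variety has a presentation with all $k_i>0$ \cite{Craw}. Its ample cone is the $\fS$-invariant part of the ample cone of its Abelianization \cite{Kal1}. So if it is Fano, it satisfies Definition \ref{def:X}.
\end{eg}

The cohomology of $X$ is of type $(p,p)$. By Ellingsrud--Str{\o}mme \cite{ES},
\begin{equation}\label{eq:ES}
H^{2p}(X,\CC)\cong H^{2p+2\ell}(X^{\ab},\CC)^{\mathrm{sign}}\qquad\text{for all }p\in\ZZ.
\end{equation}

Every arrow of $Q^{\ab}$ gives a toric divisor of $X^{\ab}$. Indeed, the flows with net inflow $\theta$ form a lattice polytope with interior point $(1,\dots,1)$, so a coordinate that never vanished on it would be constant. That arrow would disconnect $Q^{\ab}$, which is impossible since all $n_i\ge2$.

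Take a variable $x_e$ for each arrow $e$ of $Q^{\ab}$. For $t\in\Gm^\rho$, let $H_t\subset\Gm^{\dim V}$ be defined by
\[\prod_{e\text{ into }v}x_e\Big/\prod_{e\text{ out of }v}x_e=(-1)^{r_i-1}t_i\qquad\text{for all $v$ over }i\ge1.\]
The \emph{Hori--Vafa hypersurface} is $A_{t,c}=\{\sum x_e=c\}\subset H_t$. Its Newton polytope is the smooth Fano polytope of $X^{\ab}$. Both $A_{t,c}$ and $H_t$ are preserved by $\fS$. We write $\varepsilon(w)=\det(w|V)$ for $w\in\fS$.

\subsection{The Laurent polynomial}
Let $n=r+k$. Take variables $y_{l,j}$ for $1\le l\le r$ and $1\le j\le k$. Put $y_{l,0}=y_{l,k+1}=1$, and $x_{l,j}=y_{l,j}/y_{l,j+1}$ for $0\le j\le k$. Let $M_l$ be the $n\times n$ matrix which is the identity outside the block of rows and columns $l,\dots,l+k$, and whose block is
\[\begin{pmatrix}x_{l,0}&&&\\1&x_{l,1}&&\\&\ddots&\ddots&\\&&1&x_{l,k}\end{pmatrix}.\]
Set $M(y)=M_r\cdots M_1$ and
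\[L(y)=y_{1,k}+\sum_{l=1}^r\sum_{j=1}^{k-1}\frac{y_{l,j}}{y_{l,j+1}}+\sum_{l=1}^{r-1}\sum_{j=1}^k\frac{y_{l+1,j}}{y_{l,j}}.\]

\begin{mydef}\label{def:W}
Order the arrows of $Q$ in any way, and take an $r_i\times k_i$ array of variables $y^i$ for each $i\ge1$. For $i=\rho,\dots,1$ in turn, define lower triangular matrices
\[B_i=\prod_{a^-=i}S_a,\qquad S_i=\diag(t_iB_i,1_{k_i})\,M(y^i),\]
and cut the diagonal of $S_i$ into square blocks $S_a$ of size $r_{a^-}$, one for each arrow with $a^+=i$. An empty product is the identity matrix. Set
\[W_t=\sum_{i=1}^\rho\bigl(L(y^i)+(S_i)_{r_i,1}\bigr)
=\sum_{i=1}^\rho\Bigl(L(y^i)+t_i\sum_{l=1}^{r_i}\frac{(B_i)_{r_i,l}}{y^i_{l,1}}\Bigr).\]
\end{mydef}

\begin{eg}
For $\Gr(n,r)$ this is $L(y)+t/y_{r,1}$, the Eguchi--Hori--Xiong superpotential. Next take $(r_1,r_2)=(2,1)$, with three arrows $0\to1$ and two arrows $1\to2$. Then $X$ is a $\PP^3$-bundle over $\Gr(3,2)$. With $x_0x_1x_2x_3=1$, we have
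\[B_1=\begin{pmatrix}t_2x_0&0\\1&x_1\end{pmatrix}\begin{pmatrix}x_2&0\\1&x_3\end{pmatrix}\]
and
\[W_t=t_2x_0+x_1+x_2+x_3+y_1+\frac{y_2}{y_1}+t_1\Bigl(\frac{x_1+x_2}{y_1}+\frac{x_1x_3}{y_2}\Bigr).\]
\end{eg}

\begin{lem}\label{lem:W}
The Laurent polynomial $W$ has the following properties.
\begin{enumerate}
\item Give $y^i_{l,j}$ degree $k_i+l-j$ and $t_i$ degree $\theta_i$. Then $(S_i)_{p,p'}$ is homogeneous of degree $r_i+p'-p$, and $W$ is homogeneous of degree $1$.
\item Each $y^i_{l,j}$ occurs in $W$ only with exponents $0$ and $\pm1$.
\item For general $t$, the origin is an interior point of the Newton polytope of $W_t$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $e_l(p)$ be $p+k$ for $p\le l$, be $p-l$ for $l<p\le l+k$, and be $p$ otherwise. The entry $(M_l)_{p,p'}$ has degree $e_{l-1}(p')-e_l(p)$. So $M_{p,p'}$ has degree $p'-p-k$ if $p\le r$, and $p'-p+r$ if $p>r$. By descending induction $(t_iB_i)_{p,p'}$ has degree $n_i+p'-p$, and the claim follows.

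(2) Regard the $x^i_{l,j}$ as independent variables. Call a lower triangular matrix $S$ \emph{tracked} if it has degree at most one in each variable $x$, and for each $x$ there is an index $p_x$ such that $x$ occurs in $S_{p,p'}$ only when $p'\le p_x\le p$. Each $M_l$ is tracked. A product of tracked matrices in disjoint sets of variables is tracked. The diagonal blocks of a tracked matrix are tracked, and involve disjoint sets of variables.

By descending induction on $i$, the matrices $S_a$ with $a^-<i\le a^+$ are tracked and involve disjoint sets of variables, and $S_i$ is tracked. Now each $y_{l,j}$ occurs only in $x_{l,j}$ and $x_{l,j-1}$, with exponents $1$ and $-1$. This proves the claim for $(S_i)_{r_i,1}$, and it is clear for $L$.

(3) The coefficients of $W$ are positive, so no monomial cancels for general $t$. Let $\nu$ be a linear functional that is non-negative on all exponents, and suppose that it vanishes on the variables of the vertices after $i$. The terms of $L(y^i)$ give $0\le\nu(y^i_{l,j})\le\nu(y^i_{r_i,1})$. The entry $(B_i)_{r_i,r_i}$ is a monomial in later variables, so $\nu(y^i_{r_i,1})\le0$. By descending induction, $\nu=0$.
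\end{proof}

We call the action of $\Gm$ defined by the grading in (1) \emph{scaling}.

\subsection{A Calabi--Yau compactification}\label{sec:CY}
Let $\Omega$ be the logarithmic volume form on the torus with coordinates $y$. Let $Y=Y_{t,c}$ be the closure of $\{W_t=c\}$ in $P=(\PP^1)^N$.

\begin{prop}\label{prop:CY}
For $N\ge2$ and general $(t,c)$, the hypersurface $Y$ has degree $(2,\dots,2)$, and is irreducible and normal with canonical singularities. In particular $K_Y$ is trivial, and $H^i(Y,\cO_Y)=0$ for $0<i<N-1$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:W}, $W_t$ has a simple pole along each toric divisor of $P$. So the form $\Omega/(W_t-c)$ has divisor $-Y$. Choose a resolution $\tilde P\to P$ which is an isomorphism over the torus, has simple normal crossings boundary $\bigcup E_j$, and on which $W_t$ is a morphism to $\PP^1$. The general fibre $\tilde Y$ is smooth and transverse to the boundary.

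The order $a_j$ of $\Omega$ along $E_j$ is at least $-1$, with equality only if $E_j$ defines a toric valuation. In that case $W_t$ has a pole along $E_j$, by Lemma \ref{lem:W}(3). Thus $\Omega/(W_t-c)$ has no pole along any $E_j$. It follows that $(P,Y)$ is plt, so $Y$ is normal \cite[Proposition 5.51]{KM}. The residue form is regular on $\tilde Y$, so $Y$ is canonical. It is connected because it is ample.
\end{proof}

We choose $\tilde P$ over the generic point of $\Gm^\rho$ and spread it out. This gives a dense open subscheme $\cU\subset\Gm^\rho\times\mathbb A^1$ over some $\ZZ[1/D]$ with the following properties. Over $\cU$, the variety $\tilde P$ and its boundary strata are smooth and projective, $\tilde Y$ is smooth and transverse to the strata, and the orders of $\Omega$ and $W_t$ along the $E_j$ are constant. The divisors $E_j$ that meet $\tilde Y$ have $a_j\ge0$, and these numbers are the discrepancies. Let $\tilde Y_I$ be the set of points of $\tilde Y$ that lie on $E_j$ exactly for $j\in I$. Then
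\[E_{\st}(Y)=\sum_IE(\tilde Y_I)\prod_{j\in I}\frac{uv-1}{(uv)^{a_j+1}-1},\qquad
\#_{\st}Y=\sum_I\#\tilde Y_I(\FF_q)\prod_{j\in I}\frac{q-1}{q^{a_j+1}-1},\]
for $(t,c)$ in $\cU(\CC)$ and $\cU(\FF_q)$ respectively. The first expression is constant on $\cU(\CC)$.

\section{Whittaker functions and the Bernstein centre}\label{sec:whittaker}
\subsection{Background on $p$-adic groups}
Let $F$ be a $p$-adic field with integers $\cO$, maximal ideal $\fp=(\varpi)$ and residue field $\FF_q$. Fix a character $\psi$ of $F$ that is trivial on $\fp$ but not on $\cO$. We use the self-dual measure $dx$, so that $\vol(\cO)=q^{1/2}$. We put $d^\times x=dx/|x|$, and $dg=|\det g|^{-n}\prod dg_{p,p'}$ on $\GL_n=\GL_n(F)$.

Let $\sG$ be a product of such groups, with upper unipotent subgroup $U$ and lower triangular subgroup $B^-$. On each factor put $\delta(b)=\prod_p|b_{p,p}|^{n+1-2p}$. For $u\in U$, let $\langle u\rangle$ be the sum of the superdiagonal entries, and put $\psi(u)=\psi(\langle u\rangle)$. A \emph{Whittaker function} is a function on $\sG$ with $f(ug)=\psi(u)f(g)$. The group acts on these by right translation $R$. Let $\cW(\sG)$ be the space of smooth Whittaker functions with compact support modulo $U$. We use five standard facts.

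\smallskip
(F1) \emph{The Bernstein centre} \cite{Ber}. The centre $\fz(\sG)$ consists of the functions of cuspidal support that are regular on each Bernstein component. It acts naturally on all smooth representations, compatibly with normalised parabolic induction. Its elements are invariant distributions. On vectors fixed by a given compact open subgroup, each acts as a compactly supported function.

\smallskip
(F2) \emph{Gamma factors} \cite{HT}. The cuspidal support of an irreducible representation of $\GL_n$ corresponds to a semisimple representation of the Weil group, its \emph{parameter}. This is compatible with gamma factors of pairs, and we use the same letter for a representation and its parameter. Expand
\[\Gamma(\phi;s):=\gamma(1-s,\phi^\vee,\psi^{-1})=\sum_d\Gamma_d(\phi)q^{-ds}\]
as a Laurent series in $q^{-s}$. It is multiplicative in direct sums, and $\Gamma_d(\phi\otimes\xi)=\xi(\varpi)^d\Gamma_d(\phi)$ for unramified $\xi$. If $\phi$ is irreducible and ramified, the only non-zero term has $-d$ equal to the Swan conductor of $\phi$. For an unramified character with value $z$ at $\varpi$,
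\begin{equation}\label{eq:unr}
\Gamma(z;s)=-q^{-1/2}\,\frac{1-q^{1-s}z}{1-q^{-s}z}.
\end{equation}
For a tame character $\chi$ of the unramified extension of degree $e$,
\begin{equation}\label{eq:gauss}
\Gamma_0(\operatorname{Ind}\chi)=(-1)^{e-1}q^{-e/2}\sum_{x\in\FF_{q^e}^\times}\chi(x)\psi(-\tr x).
\end{equation}

(F3) \emph{Plancherel measure} \cite{Wal,Sha}. A \emph{class} is an irreducible representation of the Weil group up to unramified twist. Decompose the parameter of a tempered $\pi$ as $\bigoplus_\alpha\pi^\alpha$ according to class. The Plancherel measure $d\mu$ is invariant under twisting any one $\pi^\alpha$ by a unitary unramified character. This follows from Harish-Chandra's product formula, because the factor attached to two discrete series of different classes is constant under such twists.

\smallskip
(F4) \emph{The Whittaker--Plancherel formula} \cite{BP}. Each $f\in\cW(\sG)$ satisfies $f(g)=\int f_\pi(g)\,d\mu(\pi)$, where $f\mapsto f_\pi$ is an equivariant map to the Whittaker model of $\pi$. The function $f_\pi$ is determined by the integrals of $f$ against the $\psi^{-1}$-Whittaker model of $\pi^\vee$.

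\smallskip
(F5) \emph{The local functional equation} \cite[Theorem 2.7]{JPSS}. Let $n=r+k>r$, and put
\[\iota(g)=\begin{pmatrix}0&g\\1_k&0\end{pmatrix}\qquad(g\in\GL_r).\]
Let $\mathsf X\subset\GL_n$ be the group of unipotent matrices whose off-diagonal entries lie in rows $k+1,\dots,n$ and columns $2,\dots,k$. Let $\Sigma$ and $\pi$ be irreducible generic representations of $\GL_n$ and $\GL_r$. For $f$ in the Whittaker model of $\Sigma$ and $f'$ in the $\psi^{-1}$-Whittaker model of $\pi^\vee$,
\begin{multline*}
\int_{U\backslash\GL_r}f(\iota(g))f'(g)|\det g|^{s-\frac k2}dg\\
=\omega_\pi(-1)^{n-1}\Gamma(\Sigma\otimes\pi^\vee;s)\int_{U\backslash\GL_r}\int_{\mathsf X}f(\diag(1_k,g)x)f'(g)|\det g|^{s-1+\frac k2}dx\,dg.
\end{multline*}
Here $\omega_\pi$ is the central character. This is the case $j=k-1$ of the cited theorem, transported by the outer automorphism. On each set $\{\val\det g=d\}$ the function $f\circ\iota$ has compact support modulo $U$, and it vanishes there for $d\ll0$.

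\subsection{Integral representations}
Consider a triple $(\cT,\beta,\Phi)$. Here $\cT$ is the group of $F$-points of a split torus with a scaling action, $\Phi$ is a locally constant function on $\cT$, and $\beta\colon\cT\to B^-$ is a morphism. We assume that scaling by $\cO^\times$ multiplies $\beta$ on the left and right by diagonal matrices with unit entries. By Lemma \ref{lem:W}(1), the matrices of Definition \ref{def:W} have this property.

\begin{mydef}
A number $I$ is a \emph{value} of $\int_\cT\Psi$ if, for every compact $C\subset\cT$ and every $\epsilon>0$, there is a compact open $\cO^\times$-invariant set $C'\supset C$ with $|I-\int_{C'}\Psi|<\epsilon$. The triple \emph{represents} $\zeta\in\fz(\sG)$ if $(\zeta f)(1)$ is a value of
\[\int_\cT f(\beta)\,\delta(\beta)^{-1/2}\,\Phi\]
for every $f\in\cW(\sG)$.
\end{mydef}

We do not require values to be unique. Uniqueness will be needed, and proved, only for the final integral.

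\begin{prop}\label{prop:ops}
Suppose that $(\cT,\beta,\Phi)$ represents $\zeta\in\fz(\sG)$.
\begin{enumerate}
\item Let $\sG=\GL_r\times\GL_r\times\sG'$ and $\beta=(\beta_1,\beta_2,\beta')$. Then $(\cT,(\beta_2\beta_1,\beta'),\Phi)$ represents $(\pi,\pi')\mapsto\zeta(\pi,\pi,\pi')$.
\item Let $\mathsf L\subset\sG$ be a block diagonal Levi subgroup, and let $\beta_{\mathsf L}$ be the block diagonal part of $\beta$. Then $(\cT,\beta_{\mathsf L},\Phi)$ represents the element $\zeta_{\mathsf L}$ obtained by evaluating $\zeta$ on direct sums of parameters.
\item Multiply $\Phi$ by the characteristic function of the set where one component of $\beta$ has determinant of valuation $d$. The resulting triple represents the part of $\zeta$ of degree $d$ under unramified twists of that factor.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\eta_\nu$ be the characteristic function of the set of $ub\in UB^-$ for which $b$ and $b^{-1}$ have entries in $\fp^{-\nu}$. Let $K$ be a principal congruence subgroup, and let $e_K$ denote averaging over $K$ on the right. Suppose that $f$ is a bounded measurable Whittaker function, right invariant under $K\cap B^-$. Then $\eta_\nu f$ lies in $\cW(\sG)$ and has the same invariance. Since $K=(K\cap U)(K\cap B^-)$ and $\psi$ is trivial on $K\cap U$,
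\begin{equation}\label{eq:limit}
(\zeta(\eta_\nu f))(1)=(\zeta e_K(\eta_\nu f))(1)\longrightarrow(\zeta e_Kf)(1)\qquad(\nu\to\infty).
\end{equation}
The limit follows from (F1) and dominated convergence. Note also that a limit of values of $\int\eta_\nu(\beta)\Psi$ is a value of $\int\Psi$.

(1) Let $f\in\cW(\GL_r\times\sG')$ be $K$-invariant. Define $f_\nu\in\cW(\sG)$, supported on $UB^-$ in the first variable, by
\[f_\nu(ub,g,g')=\psi(u)\eta_\nu(b)f(gb,g').\]
Then $f_\nu(\beta)=\eta_\nu(\beta_1)f(\beta_2\beta_1,\beta')$. Restrict $\zeta$ to one Bernstein component of the first factor, and to the finitely many components of $\GL_r\times\sG'$ that support $f$. There it is a finite sum of products $\zeta_1\otimes\zeta_2$. For each product,
\[((\zeta_1\otimes\zeta_2)f_\nu)(1)=(\zeta_1(\eta_\nu\cdot\zeta_2f))(1).\]
By \eqref{eq:limit}, this tends to $(\zeta_1\zeta_2f)(1)$, and it vanishes unless the first component has $K$-fixed vectors. There are finitely many such components, and summing over them proves (1).

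(2) Let $\mathsf P^\pm=\mathsf L\mathsf N^\pm$ be the upper and lower parabolic subgroups. For $f\in\cW(\mathsf L)$, define a bounded Whittaker function almost everywhere on $\sG$ by
\[f^\sharp(n^+ln^-)=\psi(n^+)\delta_{\mathsf P^+}(l)^{1/2}f(l).\]
The integrand for $f^\sharp$ and $\beta$ equals the integrand for $f$ and $\beta_{\mathsf L}$. By \eqref{eq:limit}, it suffices to show that $(\zeta e_Kf^\sharp)(1)=(\zeta_{\mathsf L}f)(1)$ for small $K$.

The formula $\mathbf f\mapsto\int_{\mathsf P^-\backslash\sG}R(g^{-1})\mathbf f(g)^\sharp\,dg$ defines a $\sG$-map from the normalised induction $\operatorname{Ind}_{\mathsf P^-}^{\sG}\cW(\mathsf L)$ to smooth Whittaker functions. Up to a constant depending only on $K$, it sends the $K$-invariant section with support $\mathsf P^-K$ and value $f$ at $1$ to $e_Kf^\sharp$. By (F1), $\zeta e_Kf^\sharp=e_K(\zeta_{\mathsf L}f)^\sharp$. Now evaluate at $1$.

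(3) The part of $\zeta$ of degree $d$ is the restriction of the distribution $\zeta$ to the set $\{\val\det=d\}$. So apply the hypothesis to the restriction of $f$ to that set.
\end{proof}

\subsection{The Grassmannian step}
It remains to interpret the passage from $B_i$ to $S_i$. Fix $n=r+k>r$, and let $\mathsf N\subset\GL_n$ be the group of matrices $\left(\begin{smallmatrix}1_k&A\\0&1_r\end{smallmatrix}\right)$.

\begin{lem}\label{lem:chart}
There are an open embedding $y\mapsto u(y)$ of $\Gm^{rk}$ in $\mathsf N$, with homogeneous entries, and a morphism $y\mapsto v(y)$ to the upper unipotent subgroup of $\GL_r$, such that $du=\delta(M(y))^{-1/2}d^\times y$ and
\[\psi(v)\psi(u)^{-1}f\bigl(\iota((-1)^kgv^{-1})u\bigr)=\psi\bigl(-L(y)-S_{r,1}\bigr)f(S)\]
for every Whittaker function $f$ and every $g\in\GL_r$. Here $S=\diag(g,1_k)M(y)$.
\end{lem}
\begin{proof}
Let $R_l$ be the $k\times k$ unipotent bidiagonal matrix with superdiagonal $x_{l,1},\dots,x_{l,k-1}$. Define column vectors
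\[A_l=(R_{l-1}\cdots R_1)^{-1}\bigl((-1)^{k-j}y_{l,j}\bigr)_{j=1}^k,\]
and let $u(y)$ correspond to $A=(A_1,\dots,A_r)$. This change of variables is triangular, so $du=\prod dy_{l,j}=\delta(M)^{-1/2}d^\times y$. By induction on $l$, rows $l+1,\dots,l+k$ of $M_l\cdots M_1$ form the matrix $R_l\cdots R_1(1_k,A_1,\dots,A_l,0)$.

Put $b=\diag((-1)^k1_r,1_k)M$. Then $b=M_r'\cdots M_1'$, where $M_l'$ is $M_l$ with $x_{l,0}$ multiplied by $(-1)^k$. The $(l+k,l)$ entry of $(M_l')^{-1}$ is $1$. Hence the lower left $r\times r$ block $v$ of $b^{-1}$ is upper unipotent, and
\[v_{l,l+1}=\bigl((M_l')^{-1}(M_{l+1}')^{-1}\bigr)_{l+k,l+1}=-\sum_{j=1}^ky_{l+1,j}/y_{l,j}.\]
Put $v'=(R_r\cdots R_1)^{-1}$. We have shown that
\[\iota(1)u=\begin{pmatrix}v&0\\0&v'\end{pmatrix}\begin{pmatrix}1_r&C\\0&1_k\end{pmatrix}b\]
for some $C$, and that $\langle u\rangle-\langle v\rangle-\langle v'\rangle=L(y)$. Comparing first columns gives $C_{l,1}=-b_{l,1}$. Therefore
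\[\iota((-1)^kgv^{-1})u=\begin{pmatrix}1_r&(-1)^kgC\\0&v'\end{pmatrix}S,\qquad((-1)^kgC)_{r,1}=-S_{r,1}.\qedhere\]
\end{proof}

We next approximate $(U,\psi)$ by compact subgroups, following Howe and Rodier \cite{Rod}. For $h\ge0$, let $J_h\subset\GL_n$ be the group of matrices $1+\xi$ with
\[\xi_{p,p'}\in\fp^{-h(p'-p)}\quad(p<p'),\qquad\xi_{p,p'}\in\fp^{1+h(1+p-p')}\quad(p\ge p').\]
It is the product $(J_h\cap U)(J_h\cap B^-)$, and has the character $\psi_h(1+\xi)=\psi(\sum\xi_{p,p+1})$. Let $f_h$ be the Whittaker function supported on $UJ_h$ that restricts to $\psi_h$ on $J_h$. Let $m_h(\pi)$ be the multiplicity of $\psi_h$ in $\pi$.

\begin{lem}\label{lem:howe}
These subgroups have the following properties.
\begin{enumerate}
\item A Whittaker function $f$ that transforms on the right by $\psi_h$ agrees with $f(1)f_h$ on the stabiliser of the first basis vector $e_1$.
\item For $\zeta\in\fz(\GL_n)$ we have $(\zeta f_h)(1)=\vol(J_h)\int\zeta(\pi)m_h(\pi)\,d\mu(\pi)$.
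\item On each connected component of the tempered dual $m_h$ is constant, and it equals $1$ for large $h$.
\end{enumerate}
\end{lem}
\begin{proof}
After a diagonal conjugation, $J_h=1+\fj$, where $\fj$ consists of the integral matrices that are strictly upper triangular modulo $\fp^{h+1}$. Both characters become $1+\xi\mapsto\psi(\varpi^{-h}\tr E\xi)$, where $E$ is the lower shift matrix. For the corresponding pairing, $\fj^\perp$ consists of the integral matrices that are upper triangular modulo $\fp^{h+1}$.

Suppose that $ge_1=e_1$ and $f(g)\ne0$. The two characters agree on $U\cap gJ_hg^{-1}$. By duality, there is $\xi\in E+\fj^\perp$ such that $g\xi g^{-1}-E$ is upper triangular. The matrix $c(\xi)=(e_1,\xi e_1,\dots,\xi^{n-1}e_1)$ lies in $J_h$, and $gc(\xi)=c(g\xi g^{-1})$ lies in $U$. So $g\in UJ_h$, which proves (1).

Similarly, if $ge_1=e_1$ and $g$ intertwines $\psi_h$ with itself, then we can take both $\xi$ and $g\xi g^{-1}$ in $E+\fj^\perp$, and so $g\in J_h$. Extend $\psi_h$ by zero to $\GL_n$. Then
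\[(\zeta f_h)(1)=\vol(J_h\cap U)^{-1}\int_U\psi(u)^{-1}(\zeta\psi_h)(u)\,du=(\zeta\psi_h)(1),\]
because $\zeta\psi_h$ transforms by $\psi_h$ on both sides. The Plancherel formula gives (2).

The restriction of an induced representation to a compact subgroup does not change under unramified twists, so $m_h$ is constant on connected components. A function in the Whittaker model of $\pi$ is determined by its restriction to the stabiliser of $e_1$ \cite{JS}, so $m_h\le1$ by (1). Finally, take $f$ in the Whittaker model with $f(1)\neq0$. For large $h$ it is fixed by $J_h\cap B^-$. Its average against $\psi^{-1}$ over $J_h\cap U$ is then non-zero and transforms by $\psi_h$.
\end{proof}

From now on, an integral over the tempered dual means the sum of the integrals over its connected components. For $\varphi\in C_c^\infty(F^\times)$ and a representation $\pi$ of $\GL_r$, put
\[\hat\varphi(\pi)=\int\varphi(t)\,\omega_\pi((-1)^{r-1}t)\,d^\times t.\]

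\begin{prop}\label{prop:step}
Suppose that $(\cT,(B,\beta'),\Phi)$ represents $\zeta\in\fz(\GL_r\times\sG')$. Put
\begin{equation}\label{eq:transfer}
\zeta'(\Sigma,\pi')=\sum_d\int\zeta(\pi,\pi')\,\Gamma_d(\Sigma\otimes\pi^\vee)\,\hat\varphi(\pi)\,d\mu(\pi).
\end{equation}
Assume that, on each Bernstein component of $\GL_n\times\sG'$, only finitely many connected components contribute to the integral. Then $\zeta'\in\fz(\GL_n\times\sG')$ is represented by
\[\Bigl(\cT\times F^\times\times(F^\times)^{rk},\ (S,\beta'),\ \Phi\,\varphi(t)\,\psi(-L(y)-S_{r,1})\Bigr),\]
where $S=\diag(tB,1_k)M(y)$.
\end{prop}
\begin{proof}
For fixed components, invariance under unramified twists of $\pi$ leaves only finitely many $d$ in \eqref{eq:transfer}. So $\zeta'$ is regular, and lies in the centre. For a smooth Whittaker function $f$ on $\GL_n\times\sG'$, put
\[f^\iota(g,g')=|\det g|^{-k/2}f(\iota(g),g'),\qquad\Lambda(f)=\int\varphi(t)\,(\zeta f^\iota)((-1)^kt,1)\,d^\times t.\]
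Write $\mathsf N_h=\mathsf N\cap J_h$ and $\mathsf X_h=\mathsf X\cap J_h$. Write $J_h^r$ and $f_h^r$ for the analogues of $J_h$ and $f_h$ in $\GL_r$. We claim that for $f\in\cW(\GL_n\times\sG')$ and all large $h$,
\begin{equation}\label{eq:claim}
\int_{\mathsf N_h}\Lambda(R(u)f)\,\psi(u)^{-1}du=(\zeta'f)(1).
\end{equation}

The functional $\Lambda$ transforms by $\psi$ under $U\cap(\GL_k\times\GL_r)$. So the left side of \eqref{eq:claim} is $\vol(\mathsf N_h)\Lambda(\bar f)$, where $\bar f$ is the average of $f$ against $\psi^{-1}$ over $J_h\cap U$. For large $h$, the function $\bar f$ transforms by $\psi_h$. It is supported in the same finitely many Bernstein components as $f$, and $(\zeta'\bar f)(1)=(\zeta'f)(1)$. On functions of a given level, $\Lambda$ depends on only finitely many values, so we may decompose $\bar f$ by (F4). Thus we may fix $\pi'$, and suppose that $\bar f$ lies in the Whittaker model of an irreducible $\Sigma$.

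By Lemma \ref{lem:howe}(1), $\bar f(\diag(1_k,g)x)$ is $\bar f(1)f_h^r(g)$ for $x\in\mathsf X_h$, and is zero for other $x\in\mathsf X$. Compare coefficients of $q^{-ds}$ in (F5), and use (F4) for $\GL_r$. We find that the restriction of $\bar f^\iota$ to $\{\val\det=d\}$ is
\[\bar f(1)\vol(\mathsf X_h)\,\gamma_df_h^r,\]
where $\gamma_d\in\fz(\GL_r)$ is the function $\pi\mapsto\omega_\pi(-1)^{n-1}\Gamma_d(\Sigma\otimes\pi^\vee)$. Parts (2) and (3) of Lemma \ref{lem:howe}, with the finiteness assumption, now give
\[\vol(\mathsf N_h)\Lambda(\bar f)=\vol(\mathsf N_h)\vol(\mathsf X_h)\vol(J_h^r)\,\zeta'(\Sigma,\pi')\bar f(1)\]
for large $h$, uniformly on each Bernstein component. Place $\GL_r$ in the lower right corner of $\GL_n$. The positions of the entries of $\mathsf N$, $\mathsf X$ and $\GL_r$ fall into pairs $(p,p')$, $(p',p+1)$ with $p<p'$. The two lattices in each pair are dual, so the product of the three volumes is $1$. This proves \eqref{eq:claim}.

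Now substitute $u=u(y)$. The sets $\{y:u(y)\in\mathsf N_h\}$ are open and $\cO^\times$-invariant, and they exhaust the torus. With arbitrarily small error, we can therefore replace the domain in \eqref{eq:claim} by a compact open invariant set $C_1$ that contains any given compact set. Since $(-1)^kt$ is central, we may replace $(R(u)f)^\iota$ by $\psi(v)R(v^{-1})(R(u)f)^\iota$ in the definition of $\Lambda$. By Lemma \ref{lem:chart}, the integral over $C_1$ is then $(\zeta f_1)(1)$, where
\[f_1(g,g')=\int_{C_1}\!\int\varphi(t)\,|\det tg|^{-k/2}\,\delta(M)^{-1/2}\,\psi(-L-S_{r,1})\,f(S,g')\,d^\times t\,d^\times y\]
and $S=\diag(tg,1_k)M$. The function $f_1$ lies in $\cW(\GL_r\times\sG')$. For lower triangular $g$ we have $\delta(S)=\delta(g)|\det tg|^k\delta(M)$. Applying the hypothesis on $\zeta$ to $f_1$ completes the proof.
\end{proof}

\section{The oscillatory integral}\label{sec:osc}
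Let $X$ be as in Definition \ref{def:X}, and fix $(t,c)\in\cU(\cO)$. Let $dt'$ be the invariant probability measure on $\prod_it_i(1+\fp)$. Let $\lambda$ be the push-forward of the measure $q^{N/2}dt'\,d^\times y$ to $F$ under the map $(t',y)\mapsto W_{t'}(y)$. On the compact family of spaces $\tilde P(F)$, the form $\Omega$ has only simple poles, and $W$ has a pole along each of them. Hence
\begin{equation}\label{eq:growth}
\lambda(\fp^{-j})=O(j^N)\qquad(j\to\infty).
\end{equation}
For $s\in\cO$ of valuation $m<\infty$, define
\[\cJ(s)=\int_{sx\in\cO}\psi(-sx)\,d\lambda(x).\]
This is the improper integral of $\psi(-sW)$ over the whole torus. Indeed, scaling by $1+\fp$ preserves the measure, and the average of $\psi(-sW)$ under this scaling vanishes wherever $sW\notin\cO$.

\subsection{The spectral formula}
Let $\varphi_i$ be the multiple of the characteristic function of $s^{\theta_i}t_i(1+\fp)$ that has integral $1$.

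\begin{prop}\label{prop:spectral}
Let $\pi_0$ be the trivial character. Then
\begin{equation}\label{eq:spectral}
q^{-N/2}\cJ(s)=\sum_{(d_a)}\int\prod_a\Gamma_{d_a}(\pi_{a^-}\otimes\pi_{a^+}^\vee)\prod_{i=1}^\rho\hat\varphi_i(\pi_i)\,d\mu(\pi_i).
\end{equation}
The sum is over integers $d_a$, and $\pi_i$ runs over tempered representations of $\GL_{r_i}$. Only tame parameters contribute. If $m>0$, only unramified parameters contribute.
\end{prop}

We will also meet partial versions of this integral. Fix the $d_a$ and a vertex $j\ge1$. Merge the arrows into $j$ into a single arrow, with any degree. At the tail of this arrow, and of each arrow with $a^-<j<a^+$, place an irreducible representation of the appropriate rank; we call these \emph{external}. The \emph{partial integral} uses only the factors with $a^+\ge j$ and $i\ge j$, and is taken over $\pi_j,\dots,\pi_\rho$.

\begin{lem}\label{lem:flow}
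The contributions of the connected components are restricted as follows.
\begin{enumerate}
\item A connected component that contributes to a term of \eqref{eq:spectral} has tame parameters, and has unramified parameters if $m>0$.
\item If the external representations range over fixed Bernstein components, only finitely many connected components contribute to a partial integral.
\end{enumerate}
\end{lem}
\begin{proof}
Take a component that contributes. Let $\sigma$ be the largest slope of a class that occurs, and call a class \emph{extreme} if it is ramified and has slope $\sigma$. The series $\Gamma$ attached to an arrow is a product over pairs of classes, one at each end. Consider a pair whose parts have dimensions $e$ and $e'$. By (F2), its factor involves only powers $q^{-ds}$ with $d\ge-\sigma ee'$. If exactly one of the two classes is extreme, then every constituent of their tensor product is ramified of slope $\sigma$, so only $d=-\sigma ee'$ occurs.

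By (F3), some term in the expansion of the integrand is invariant under unramified twists of each $\pi_i^\alpha$. The factor $\hat\varphi_i$ has degree $m\theta_i\dim\pi_i^\alpha$ under such twists. So in this term the exponents $d$ entering $(i,\alpha)$, minus those leaving it, sum to $m\theta_i\dim\pi_i^\alpha$.

Label $\dim\pi_i^\alpha$ of the vertices of $Q^{\ab}$ over $i$ by $\alpha$. To each of the $ee'$ arrows that belong to a pair of classes, assign the number $\sigma+d/ee'\ge0$. The net inflow at each vertex over which we integrate is $(\sigma+m)\theta_i$. Nothing flows between an extreme vertex and a non-extreme vertex. So if there is an extreme vertex, the weights that carry flow do not span.

In case (1), suppose that some parameter is ramified. Then there is an extreme vertex, and $(\sigma+m)\theta$ lies on a wall. This forces $\sigma=m=0$.

In case (2), suppose that $\sigma$ exceeds all external slopes. We extend the flow to $Q^{\ab}$, declaring the vertices over $i<j$ to be non-extreme. On each external arrow, share the flow into each head equally among the tails. Each of these tails then emits $\sigma r_{a^+}+O(1)$ along $a$. The constant depends only on $m$ and the $d_a$, because the balance at $j$ determines the degree of the merged arrow. Give the flow $\sigma$ to all arrows with $a^+<j$. The net inflow is now $\sigma\theta+O(1)$, and it lies on a wall. The union of the walls is a closed cone that does not contain $\theta$, so $\sigma$ is bounded. Only finitely many components have bounded slope.
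\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spectral}]
Fix $(d_a)$. Let $\cT_j$ be the torus with coordinates $t'_i$ and $y^i$ for $i>j$, and form the matrices of Definition \ref{def:W} with parameters $t'$. Put
\[\beta_j=(S_a)_{a^-\le j<a^+},\qquad
\Phi_j=\prod_{i>j}\varphi_i(t_i')\psi\bigl(-L(y^i)-(S_i)_{r_i,1}\bigr)\prod_{a^+>j}\mathbf 1_{\val\det S_a=d_a}.\]
We claim that $(\cT_j,\beta_j,\Phi_j)$ represents the integral over $\pi_{j+1},\dots,\pi_\rho$ of the factors of \eqref{eq:spectral} with $a^+>j$ and $i>j$. We view this integral as a function $\zeta_j$ of independent representations at the tails of the arrows with $a^-\le j<a^+$.

The claim is trivial for $j=\rho$. To pass from $j$ to $j-1$, first form $B_j$ using Proposition \ref{prop:ops}(1). If no arrow leaves $j$, adjoin a factor $\GL_{r_j}$ with $B_j=1$. Then apply Proposition \ref{prop:step}, whose hypothesis holds by Lemma \ref{lem:flow}(2). Finally, cut $S_j$ into blocks and fix their degrees using Proposition \ref{prop:ops}(2) and (3). Since $\Gamma$ is multiplicative, the result is $\zeta_{j-1}$.

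For $j=0$ the group is a product of copies of $F^\times$. Test against the characteristic function of the set with valuations $(d_a)_{a^-=0}$. This shows that $\zeta_0$, evaluated at the trivial character, is a value of $\int\Phi_0$. The integral of $\Phi_0$ over a compact invariant set is unchanged if we impose $W\in\cO$. By \eqref{eq:growth}, $\Phi_0$ is absolutely integrable on $\{W\in\cO\}$. So the value is unique, and equals $\int_{W\in\cO}\Phi_0$. Summing over $(d_a)$ and scaling by $s$ gives \eqref{eq:spectral}. The remaining statements are Lemma \ref{lem:flow}(1).
\end{proof}

\subsection{Unramified and tame contributions}
Let $\Fr$ denote the $q$-power Frobenius map.

\begin{thm}\label{thm:osc}
If $m>0$, then $\cJ(s)=(-1)^N\chi_m(q)$. If $m=0$, then
\[\cJ(s)=\frac{q^{-\ell}}{|\fS|}\sum_{w\in\fS}\varepsilon(w)\sum_{x\in H_t^{w\Fr}}\psi\Bigl(-s\sum_ex_e\Bigr).\]
\end{thm}
\begin{proof}
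For tame parameters all $d_a$ are non-negative, and their net inflow at $i$ is $m\theta_ir_i$. As $Q$ is acyclic, the sum \eqref{eq:spectral} is finite. If $m=0$, only the term with all $d_a=0$ remains.

\emph{The case $m>0$.} We integrate over the Iwahori component of $G(F)$. The regular functions on it are the linear combinations $\zeta$ of characters of the complex group $G$. With $\mathfrak g$ the Lie algebra of $G$, put
\[I_\kappa(\zeta)=\sum_j\kappa^j\dim(\zeta\otimes\Sym^j\mathfrak g^\vee)^G.\]
This is a rational function of $\kappa$. Macdonald's formula \cite{Mac} says that the integral of $\zeta$ over the spherical tempered representations is $q^{-\dim G/2}I_{1/q}(\zeta)$.

We need the integral over the whole component. Let $e_+$ and $e_-$ be the trivial and sign idempotents of the finite Hecke algebra. The sign type occurs once in each tempered representation of the component \cite{SZ}. So the spherical integral and the whole integral are
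\[\tau(\zeta e_+)/(q^{1/2}-q^{-1/2})^{\dim T}\quad\text{and}\quad\tau(\zeta e_-)/(q^{1/2}-q^{-1/2})^{\dim T}.\]
Here $\tau$ is the standard trace on the affine Hecke algebra, and the denominator is the volume of the Iwahori subgroup. The generic affine Hecke algebra has an involution that inverts $q^{1/2}$, negates the normalised simple generators, and fixes the Bernstein generators. It sends each normalised standard basis element to plus or minus itself, so it commutes with $\tau$. It exchanges $e_+$ and $e_-$. Therefore
\[\int\zeta\,d\mu=(-1)^{\dim T}q^{\dim G/2}I_q(\zeta).\]

Put $\Lambda_{-\kappa}=\sum_p(-\kappa)^p\Lambda^p$. Formulas \eqref{eq:unr} and \eqref{eq:spectral} now show that $(-1)^N\cJ(s)$ is the value at $\kappa=q$ of the rational function
\[I_\kappa\bigl(\theta^m\otimes\Lambda_{-\kappa}V^\vee\otimes\Sym V^\vee\bigr)=\sum_p(-\kappa)^p\chi\bigl([V/G],\Lambda^p\mathbb L\otimes\theta^m\bigr),\]
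where $\mathbb L=[V^\vee\to\mathfrak g^\vee]$ is the cotangent complex of the quotient stack.

We apply the quantization theorem \cite{Tel}, \cite[Theorem 3.29]{HL}. It says that a perfect complex has the same cohomology on $[V/G]$ as on $X$ if, on the fixed locus of each Kempf--Ness stratum, its weights are less than the weight of the determinant of the conormal bundle. On that locus, the positive weight part of $\mathbb L$ is the conormal bundle. So the weights of $\Lambda^p\mathbb L$ are at most the weight of its determinant. The weight of $\theta^m$ is negative, so the theorem applies. The rational function is therefore $\chi_m(\kappa)$.

\emph{The case $m=0$.} The integrand is constant on each tame Bernstein component. These components correspond to the Harish-Chandra series of $G(\FF_q)$. Equivalently, they correspond to geometric conjugacy classes of pairs $(w,\chi)$, where $w\in\fS$ and $\chi$ is a character of $T^{w\Fr}$. On inertia, the parameter is the sum of the representations induced from the factors of $\chi$.

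The generic member of a series occurs once in each tempered representation of its component, and occurs in no other component \cite{SZ}. So the Plancherel mass of the component is the dimension of this member divided by $\vol G(\cO)=q^{-\dim G/2}|G(\FF_q)|$. By \cite[Theorems 7.1 and 10.7]{DL}, the mass is
\[\frac{q^{\dim G/2-\ell}}{|\fS|}\sum_{(w,\chi)}\frac1{|T^{w\Fr}|},\]
where the sum is over the geometric conjugacy class.

Let $\partial\colon\Gm^{\dim V}\to T$ be the monomial map that defines $H_t$. Apply \eqref{eq:gauss} to each orbit of $w$ on the arrows of $Q^{\ab}$. This gives
\[\prod_a\Gamma_0(\pi_{a^-}\otimes\pi_{a^+}^\vee)=\varepsilon(w)\,q^{-\dim V/2}\sum_{x=w\Fr x}\chi(\partial x)^{-1}\psi\Bigl(-\sum_ex_e\Bigr).\]
The product of the $\hat\varphi_i$ is the value of $\chi$ at the central element $((-1)^{r_i-1}s^{\theta_i}t_i)_i$. Averaging over $\chi$ restricts $x$ to $H_{s^\theta t}=s\cdot H_t$, and the formula follows.
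\end{proof}

\section{The Hodge numbers of the mirror}\label{sec:hodge}
Write $A=A_{t,c}$ and $H=H_t$. Put $\#^\varepsilon A=|\fS|^{-1}\sum_w\varepsilon(w)\#A^{w\Fr}$, and let $E^\varepsilon(A)$ be the Hodge--Deligne polynomial of the $\varepsilon$-isotypic part of $H_c^*(A)$. We use the same notation for $H$.

\begin{thm}\label{thm:count}
For $(t,c)\in\cU(\FF_q)$,
\[\#_{\st}Y=q^{-\ell}\bigl(\#^\varepsilon A-q^{-1}\#^\varepsilon H\bigr)+(-1)^N\Xi(q).\]
\end{thm}
\begin{proof}
Lift $(t,c)$ to $\cU(\cO)$. The preimage of $c+\fp$ in $\tilde P(F)$ is the union of the residue discs of the points of $\tilde Y(\FF_q)$. Integrating $|\Omega|$ over these discs gives $\lambda(c+\fp)=\#_{\st}Y$. Let $ds$ be the Haar probability measure on $\cO$. For $j\ge1$ and $x\in F$,
\[\mathbf 1_{c+\fp}(x)=q^{-j}\mathbf 1_{\fp^{1-j}}(x)+\int_{\cO\setminus\fp^j}\psi(s(c-x))\,\mathbf 1_\cO(sx)\,ds.\]
Integrate against $\lambda$ and let $j\to\infty$. By \eqref{eq:growth}, we obtain
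\[\#_{\st}Y=\int_\cO\psi(sc)\cJ(s)\,ds.\]
Now apply Theorem \ref{thm:osc}. The units $s$ give the first term of the formula, and the non-units give the second.
\end{proof}

Put $b_p=\dim H^{2p}(X)$ and $a_p=\min(b_p,b_{p+1})$, and let $b(q)$ and $a(q)$ be their generating polynomials. By Poincar\'e duality $a_p=a_{N-1-p}$, and by hard Lefschetz $a_p=b_{p+1}$ for $2p\ge N-1$.

\begin{lem}\label{lem:toric}
For general $(t,c)$,
\[\frac{E^\varepsilon(A)-(uv)^{-1}E^\varepsilon(H)}{(-1)^{N-1}(uv)^\ell}=\sum_pa_pu^pv^{N-1-p}-a(uv)+\frac{b(uv)}{uv}.\]
\end{lem}
\begin{proof}
Call the left side $\Theta(u,v)$, and put $N'=N+2\ell$. Choosing a point of $H$ whose coordinates are constant over each arrow of $Q$ identifies $H$ with a torus on which $\fS$ acts linearly. The determinant of the action on its lattice is $\varepsilon\cdot\mathrm{sign}$. The proper faces of the Newton polytope of $A$ are unimodular simplices, so $A$ is non-degenerate for general $c$.

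For such a hypersurface, with smooth Fano Newton polytope, Stapledon's formula for the equivariant $\chi_y$-genus \cite{Sta} reads
\[E(A;u,1)-u^{-1}E(H;u,1)=(-1)^{N'-1}\,\varepsilon\cdot\mathrm{sign}\cdot\sum_pH^{2p}(X^{\ab})\,u^{p-1},\]
with coefficients in the representation ring of $\fS$. By \eqref{eq:ES}, $\Theta(u,1)=b(u)/u$.

The group $H_c^j(A)$ vanishes for $j<N'-1$. The Gysin map $H^j_c(A)\to H_c^{j+2}(H)(1)$ is bijective for $j>N'-1$ and surjective for $j=N'-1$ \cite{DK}. So only its kernel in degree $N'-1$, and the weight zero group $H_c^{N'}(H)$, contribute to $\Theta$. The part of $H_c^{N'-1}(A)$ of weight less than $N'-1$ comes from the boundary of a smooth toric compactification. The boundary strata are products of tori and hyperplane complements, so this part is of type $(p,p)$. Hence
\[\Theta=\sum_pa_p'u^pv^{N-1-p}+\sum_{2p<N-1}a''_p(uv)^p,\qquad a_p'=a'_{N-1-p}.\]
Setting $v=1$ gives $a_p'=b_{p+1}=a_p$ for $2p\ge N-1$. By symmetry $a_p'=a_p$ for all $p$, and then $a_p''=b_{p+1}-a_p$.
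\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a Fano framed quiver moduli space of dimension $N\ge2$, and let $Z\subset X$ be a smooth anticanonical hypersurface. For general $(t,c)$, the Calabi--Yau variety $Y$ of Proposition \ref{prop:CY} satisfies
\[E_{\st}(Y;u,v)=(-u)^{N-1}E(Z;u^{-1},v).\]
\end{thm}
\begin{proof}
Since $E_{\st}(Y)$ is constant on $\cU(\CC)$, we may take $(t,c)$ to be a general rational point. Theorem \ref{thm:count} then holds over all finite fields of almost all characteristics. The number $\#^\varepsilon A$ is $\#(A/\fS)$ if $\varepsilon$ is trivial, and $\#(A/\ker\varepsilon)-\#(A/\fS)$ otherwise. The same holds for $H$, and for $E^\varepsilon$. After clearing denominators, Theorem \ref{thm:count} therefore says that two elements of the Grothendieck ring of varieties have equal point counts over all these fields. By Katz's theorem \cite{Katz}, they have equal Hodge--Deligne polynomials. With Lemma \ref{lem:toric}, this gives
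\begin{equation}\label{eq:EY}
(-1)^{N-1}E_{\st}(Y;u,v)=\sum_pa_pu^pv^{N-1-p}-a(uv)+\frac{b(uv)}{uv}-\Xi(uv).
\end{equation}

By the Lefschetz theorems,
\[E(Z;u,v)=a(uv)+(-1)^{N-1}\sum_ph_pu^pv^{N-1-p},\]
where the $h_p=h_{N-1-p}$ are the Hodge numbers of the vanishing cohomology. Thus
\begin{equation}\label{eq:EZ}
u^{N-1}E(Z;u^{-1},v)=\sum_pa_pu^pv^{N-1-p}-a(uv)+E(Z;uv,1).
\end{equation}
The conormal sequence of $Z$ gives
\[E(Z;q,1)=\chi\Bigl(X,\Lambda_{-q}\Omega_X\cdot\frac{1-K_X}{1-qK_X}\Bigr).\]
For $|q|>1$ we have, after taking Chern characters,
\[\frac{1-K_X}{1-qK_X}=\frac1q-(q-1)\sum_{m\ge1}q^{-m-1}K_X^{-m}.\]
So $E(Z;q,1)=b(q)/q-\Xi(q)$, and the right sides of \eqref{eq:EY} and \eqref{eq:EZ} agree.
\end{proof}

\end{document}
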